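\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{A Group with Exactly Two Prices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
OpenAI recently showed that a countable group can have free p.m.p.\ actions of different costs. In this article, we exhibit a group whose free actions have exactly two costs, namely $2$ and $\infty$. Both values are attained by mixing actions, so the set of costs of the free ergodic actions of a group need not be an interval. The group is an increasing union of free groups of rank two, and we also show that every finite cost free action of a nontrivial locally free group has cost one plus the first $\ell^2$-Betti number.
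\end{abstract}

\maketitle

\section{Introduction}

The cost of a p.m.p.\ equivalence relation, defined by Levitt \cite{Le95} and developed by Gaboriau \cite{Ga00}, is the infimum of the measures of its generating sets. A group has fixed price if all of its free p.m.p.\ actions have the same cost. Gaboriau showed that a free group has fixed price equal to its rank, and asked whether all countable groups have fixed price. The answer is positive for inner amenable groups \cite{TD20}, and Tucker-Drob and Wr\'obel extended this to inner amenable groupoids \cite{TDW}. It is also positive for higher rank lattices \cite{FMW} and for products of two infinite groups \cite{Kh25}. In general it is negative: OpenAI \cite{OAI} constructed a finitely generated group whose Bernoulli shift has cost greater than $1$, and which has other free actions with cost arbitrarily close to $1$.

Thus the invariant attached to a group is a set of costs, and one would like to know what this set can be. Cost is affine under disjoint unions of actions. The simplest guess is therefore that the set is always an interval, and that this remains true when only ergodic actions are considered. The estimates of \cite{OAI} do not decide this, since they do not determine the set of costs of the group constructed there. We determine the set for a group without fixed price, and find that it has two elements.

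Throughout the article we use the word
\[
w(a,b)=a\cdot ab\cdot ab^2\cdot ab^3\cdot ab^4\cdot ab^5\cdot ab^6.
\]

\begin{thm}\label{thm:main}
Let
\[
\Gamma=\langle\, b,a_0,a_1,a_2,\dots \mid a_n=w(a_{n+1},b)\text{ for all } n\geq 0\,\rangle .
\]
Every free p.m.p.\ action of $\Gamma$ has cost $2$ or $\infty$. The Bernoulli shift of $\Gamma$ has infinite cost, and $\Gamma$ has a free mixing action of cost $2$.
\end{thm}

The group $\Gamma$ is an increasing union of free groups of rank two, so fixed price $2$ does not pass to increasing unions, although fixed price $1$ does \cite{Ga00,KM04}. Tucker-Drob singled out, as a special case of the fixed price problem, the question of whether one group can have free actions of both finite and infinite cost \cite[Section 7.2]{TD12}. Theorem \ref{thm:main} shows that it can. It also shows that the Bernoulli shift of $\Gamma$ has finite pseudocost and infinite cost, which bears on \cite[Question 7.6]{TD12}. The finite price can be made as close to $1$ as we like (Corollary \ref{cor:k}). We do not know whether the set of costs can be $\{1,\infty\}$, or whether it can be disconnected for a finitely generated group.

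The absence of intermediate costs is a feature of all locally free groups. We deduce it from a theorem of Jaikin-Zapirain \cite{JZ}.

\begin{thm}\label{thm:locfree}
Every free p.m.p.\ action of a nontrivial countable locally free group $\Delta$ has cost $1+\beta_1^{(2)}(\Delta)$ or $\infty$.
\end{thm}

Most of the work goes into showing that the Bernoulli shift of $\Gamma$ has infinite cost. For this we prove the following structural result. Here $C_R(S\,|\,H)$ denotes the cost of generating $S$ when $H$ is free of charge and any edges of $R$ may be bought (Definition \ref{def:cost}).

\begin{thm}\label{thm:structure}
There is a constant $c_0>0$ with the following property. Let $F$ be the free group on $a,b$, let $J=\langle w(a,b),b\rangle$, and consider a Bernoulli shift of $F$ with nonatomic base.
\begin{enumerate}
\item $C_{R_F}(R_F\,|\,R_J)\geq c_0$.
\item If $\Lambda\leq\Lambda'\leq J$ are finitely generated and $C_{R_F}(R_{\Lambda'}\,|\,R_\Lambda)<c_0$, then
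\[
C_{R_J}(R_{\Lambda'}\,|\,R_\Lambda)=C_{R_F}(R_{\Lambda'}\,|\,R_\Lambda).
\]
\end{enumerate}
\end{thm}

A bound like (1), for a subgroup of a free group of rank $100$, is the main step of \cite{OAI}, and our pair $J\leq F$ is modeled on the pair used there. The proof in \cite{OAI} uses random permutation models and the method of Arzhantseva and Ol'shanskii. We use Stallings folds \cite{St83}, performed a small amount at a time, which gives (2) as well. Part (2) says that for cheap sets of edges $J$ behaves like a free factor of $F$. Since no constant is lost, it can be applied at every level of an infinite tower.

\section{Preliminaries}

\subsection{Cost}

All groups are countable. All actions are free p.m.p.\ right actions on standard probability spaces unless stated otherwise, and invariant null sets are discarded without comment. If $\Delta$ acts on $(X,\mu)$ and $\Lambda\leq\Delta$, we write $R_\Lambda=\{(x,xg)\mid x\in X,\ g\in\Lambda\}$. For a Borel set $\Psi\subseteq R_\Delta$, we let
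\[
\mu^1(\Psi)=\int_X|\{y\mid (x,y)\in\Psi\}|\,d\mu(x).
\]
If $H$ is a subrelation of $R_\Delta$, then $H\vee\Psi$ is the equivalence relation generated by $H$ and $\Psi$. The \textbf{Bernoulli shift} with base $\Omega$ is the action on $\Omega^\Delta$ given by $(xg)(h)=x(gh)$. Our bases are always nonatomic.

\begin{definition}\label{def:cost}
The \textbf{cost} $C(R)$ of a subrelation $R\leq R_\Delta$ is the infimum of $\mu^1(\Psi)$ over the Borel sets $\Psi$ which generate $R$. For $H\leq S\leq R$, the \textbf{cost of $S$ over $H$ in $R$} is
\[
C_R(S\,|\,H)=\inf\{\mu^1(\Psi)\mid \Psi\subseteq R \text{ and } S\subseteq H\vee\Psi\}.
\]
A Borel set $\Psi\subseteq R_\Delta$ is \textbf{bounded} if it is contained in $\{(x,xg)\mid x\in X,\ g\in\Sigma\}$ for some finite set $\Sigma\subseteq\Delta\setminus\{1\}$.
\end{definition}

\begin{prop}\label{prop:bounded}
Let $\Lambda\leq\Lambda'\leq\Delta$ with $\Lambda'$ finitely generated. Then the infimum defining $C_{R_\Delta}(R_{\Lambda'}\,|\,R_\Lambda)$ may be taken over bounded sets.
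\end{prop}

\begin{proof}
Suppose $R_{\Lambda'}\subseteq R_\Lambda\vee\Psi$. Remove the diagonal from $\Psi$ and write the rest as an increasing union of bounded sets $\Psi_n$. Fix a finite generating set of $\Lambda'$, and let $\Theta_n$ be the set of pairs $(x,xs)$, with $s$ a generator, which are not in $R_\Lambda\vee\Psi_n$. Then $\mu^1(\Theta_n)\to0$, the set $\Psi_n\cup\Theta_n$ is bounded, and $R_{\Lambda'}\subseteq R_\Lambda\vee(\Psi_n\cup\Theta_n)$.
\end{proof}

The next observation underlies the notion of pseudocost in \cite{TD12}.

\begin{prop}\label{prop:union}
Let $\Delta$ be an increasing union of subgroups $\Delta_n$. If $C(R_\Delta)<\infty$, then $C_{R_\Delta}(R_\Delta\,|\,R_{\Delta_n})\to0$ and $C(R_\Delta)\leq\liminf_n C(R_{\Delta_n})$.
\end{prop}

\begin{proof}
Let $\Phi$ generate $R_\Delta$ with $\mu^1(\Phi)<\infty$. Then $R_\Delta=R_{\Delta_n}\vee(\Phi\setminus R_{\Delta_n})$ and $\mu^1(\Phi\setminus R_{\Delta_n})\to 0$.
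\end{proof}

We also use Gaboriau's inequality \cite{Ga02}: every free action of an infinite group $\Delta$ satisfies
\begin{equation}\label{eq:gab}
C(R_\Delta)\geq 1+\beta_1^{(2)}(\Delta).
\end{equation}

\subsection{Graphs and Folds}

Fix an action of $\Delta$ on $(X,\mu)$.

\begin{definition}
A \textbf{fibered space} is a standard Borel space $V$ with a countable-to-one Borel map $\pi:V\to X$. It carries the measure $\nu(A)=\int_X|A\cap\pi^{-1}(x)|\,d\mu(x)$.
\end{definition}

For example, $R_\Delta$ is a fibered space with $\nu=\mu^1$. Suppose $f$ is a Borel map between fibered spaces such that $\pi(f(v))$ always lies in the orbit of $\pi(v)$. Since the action preserves $\mu$, we have $\nu(f(A))\leq\nu(A)$, with equality when $f$ is injective. All of our counting arguments are instances of this fact. Choices from countable sets are made in a Borel way using the Lusin--Novikov theorem.

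\begin{definition}
A \textbf{graph over $X$} consists of fibered spaces $V$ and $E$ whose fibers have uniformly bounded size, Borel source and target maps $s,t:E\to V$, and a Borel labeling $\ell:E\to\Delta$ with finite range, such that
\[
\pi(s(e))=\pi(e)\quad\text{and}\quad\pi(t(e))=\pi(e)\ell(e).
\]
Multiple edges are allowed, and a path may cross an edge in either direction. The graph is a \textbf{forest} if it has no cycles.
\end{definition}

Now let $\Delta=F$ be the free group on $a,b$, and let $G$ be a graph over $X$ with labels in $\{a,b\}$. We say $G$ is \textbf{folded} if distinct edges with the same label never have the same source or the same target. In a folded graph, a path without backtracking reads a reduced word. As the action is free, a folded graph is a forest.

\begin{prop}\label{prop:fold}
Let $G_0$ be a graph over $X$ with labels in $\{a,b\}$, and let $\eta>0$. There are successive quotients $G_n=(V_n,E_n)$ of $G_0$, with direct limit $G_\infty=(V_\infty,E_\infty)$, such that
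\begin{enumerate}
\item $\nu(E_n)-\nu(V_n)\leq\nu(E_0)-\nu(V_0)$ for all $n\leq\infty$,
\item the map $V_n\to V_{n+1}$ is injective on the fibers outside a subset of $X$ of measure at most $\eta$, and
\item $G_\infty$ is folded.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a finite partition of $X$ into sets of measure at most $\eta$. A step is specified by a set $A$ of the partition, a label, and one of the two words ``source'' and ``target''. For each $x\in A$, we look for two distinct edges over $x$ with the given label and the same source (respectively, target). If there are any, we choose one such pair, identify the two edges, and identify their other endpoints. Each identification of two edges causes at most one identification of two vertices, so $\nu(E)-\nu(V)$ does not increase. The identified vertices lie over $A$, $Aa$ or $Ab$, according to the type of the step, which gives (2).

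Run through the finitely many types of step periodically. Every fiber is finite and so eventually stops changing. This gives (3), and it gives (1) for $n=\infty$ by dominated convergence.
\end{proof}

\section{An Expansion Lemma for Bernoulli Shifts}

Let $F$ be the free group on $a,b$ and write $w=w(a,b)$. The word $w$ has length $28$ and contains the letter $a$ seven times. We number these occurrences from $0$ to $6$, and let $p_i$ be the prefix which precedes occurrence $i$. Thus
\[
p_0=1,\qquad p_{i+1}=p_i\,ab^i,\qquad w=p_6\,ab^6 .
\]
Set $P=\{p_0,\dots,p_6\}$.

\begin{lemma}\label{lem:finite}
Every finite set $W\subseteq F$ satisfies $|WP|\geq5|W|$.
\end{lemma}

\begin{proof}
Collapse the $b$-edges of the Cayley graph of $F$. The result is a directed tree whose edges are indexed by $F$, the edge $g$ going from $g\langle b\rangle$ to $ga\langle b\rangle$. For each $g\in F$, the edges $gp_0,\dots,gp_6$ form a directed path. The paths of distinct elements $g,g'$ cannot share two consecutive edges. Indeed, $gp_i=g'p_j$ and $gp_{i+1}=g'p_{j+1}$ imply $ab^i=ab^j$, so $i=j$ and $g=g'$.

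Choose a root, and call the vertex of a path closest to the root its top. List the paths of the elements of $W$ so that the distance from the top to the root is nondecreasing. Let $e$ be an edge of one of these paths which is not incident to its top. An earlier path containing $e$ would also contain the next edge in the direction of the root, and the two paths would share two consecutive edges. Hence each path has at least five edges which lie on no earlier path.
\end{proof}

We transfer this estimate to small subsets of a Bernoulli shift, using the entropy method of Cs\'oka, Harangi and Vir\'ag \cite{CHV}. See \cite{Fr25} for a general transfer principle of this kind. From now on we fix
\[
\delta=e^{-25},\qquad c_0=\delta/100 .
\]

\begin{lemma}\label{lem:expand}
Let $(X,\mu)$ be a Bernoulli shift of $F$. If $U\subseteq X$ and $\mu(U)\leq\delta$, then $\mu(UP)\geq4\mu(U)$.
\end{lemma}

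\begin{proof}
By approximation, it suffices to treat sets $U$ which depend on finitely many coordinates and have measure $u$ with $0<u\leq e^{-24}$. Let $f_g(x)=1_U(xg)$, and let $f=(f_q)_{q\in P^{-1}}$. Then $UP$ is the set where $f$ is not the zero vector.

Fix a left-invariant linear order on $F$. For $z\in F$ and a finite valued random variable $\xi$ depending on finitely many coordinates, let $I_z(\xi)$ be the mutual information of $\xi$ and the coordinate $x(z)$, conditioned on the coordinates smaller than $z$. The coordinates are independent, so $I_z(\xi)=0$ for all but finitely many $z$, and the chain rule gives $\sum_zI_z(\xi)=H(\xi)$, the Shannon entropy of $\xi$. Also $I_z(f)\geq I_z(f_q)$ for every $q\in P^{-1}$, because $f_q$ is a function of $f$.

Put $\theta(g)=I_1(f_g)$. By invariance, $I_z(f_g)=\theta(z^{-1}g)$. In particular $\theta$ is finitely supported and $\sum_g\theta(g)=H(f_1)$. Writing $W_r=\{g\mid\theta(g)>r\}$ and using Lemma \ref{lem:finite}, we obtain
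\[
H(f)\geq\sum_{g\in F}\max_{q\in P^{-1}}\theta(gq)=\int_0^\infty|W_rP|\,dr\geq5\int_0^\infty|W_r|\,dr=5H(f_1).
\]
We have $H(f_1)\geq u\log(1/u)$. On the other hand, if $v=\mu(UP)$, then $v\geq u$ and
\[
H(f)\leq v\log(1/v)+v+7v\log2\leq v\big(\log(1/u)+6\big).
\]
Since $\log(1/u)\geq24$, these inequalities give $v\geq4u$.
\end{proof}

\section{A Grushko Lemma in the Measured Setting}

Let $A$ be a free factor of a group and let $H\leq A$. If a subgroup is generated by $H$ and $k$ further elements, then its intersection with $A$ is also generated by $H$ and $k$ further elements. We need the following version of this fact. The proof is a variant of the subdivision argument which Gaboriau used to compute the cost of free products \cite{Ga00}; a relative form of that argument for amalgams appears in \cite{OAI}.

\begin{lemma}\label{lem:grushko}
Let $T$ be a forest over $X$ whose vertex set contains $X$, with $\pi$ the identity on $X$. Let $T'$ be a Borel subgraph of $T$ with vertex set $X$, and let $A$ be the equivalence relation whose classes are the components of $T'$. Let $H\leq A$ be a subrelation, and let $\Psi$ be a bounded set whose pairs are joined in $T$ by paths of uniformly bounded length. Then there is a Borel set $\Psi'\subseteq A$ such that
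\[
\mu^1(\Psi')\leq\mu^1(\Psi)\quad\text{and}\quad(H\vee\Psi)\cap A\subseteq H\vee\Psi'.
\]
\end{lemma}

\begin{proof}
Build a graph $Y$ as follows. Start with the vertex set $X$, and for each $(x,y)\in\Psi$ attach a copy of the path in $T$ from $x$ to $y$, using new interior vertices. Let $W$ be the vertex set and $E$ the edge set of $Y$. Then
\begin{equation}\label{eq:count}
\nu(E)-\nu(W\setminus X)=\mu^1(\Psi).
\end{equation}
There is a natural finite-to-one map $\rho:Y\to T$ which is the identity on $X$. Color an edge of $Y$ gray if its image lies in $T'$, and white otherwise. Fix a Borel linear order on $E$.

We will repeatedly replace white edges by gray edges with different endpoints. The space $E$ and its measure are not changed by this. At each stage, let $\sim$ be the equivalence relation on $W$ generated by $H$ and the gray edges. A \textbf{walk} is a finite sequence of steps, each of which crosses an edge or moves within an $H$-class. We maintain the following property:
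\begin{equation}\label{eq:gray}
\text{if $u\sim v$, then $\rho(u)=\rho(v)$ or $(\rho(u),\rho(v))\in A$.}
\end{equation}

At an odd stage, group together the white edges which have the same image under $\rho$ and $\sim$-equivalent sources. In each group keep the least edge $e$, and replace every other edge $e'$ by a gray edge from $t(e)$ to $t(e')$. These two vertices have the same image, so \eqref{eq:gray} is preserved. At an even stage, do the same with sources and targets exchanged. Gray edges are never altered, so the process has a limit, which we again call $Y$.

The endpoints of a replaced white edge are joined by a walk whose only white edge is a smaller edge with the same image. The fibers of $\rho$ are finite, so by induction they are still joined by a walk in the limit. Hence any two vertices which were originally joined by a walk are joined by a walk in the limit. Moreover, in the limit, two white edges with the same image are equal as soon as their sources, or their targets, are $\sim$-equivalent.

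\begin{claim}
If $(x,y)\in(H\vee\Psi)\cap A$, then $x\sim y$.
\end{claim}

\begin{proof}[Proof of Claim]
Take a walk from $x$ to $y$ with as few white edges as possible, and suppose it has at least one. Contracting the components of $T'$ turns $T$ into another forest. By \eqref{eq:gray}, the images of the white edges of the walk form a path in this forest. The path is closed because $(x,y)\in A$, so it backtracks. Thus two consecutive white edges of the walk have the same image and are crossed in opposite directions. The part of the walk between them shows that their sources, or their targets, are $\sim$-equivalent. They are therefore the same edge. Deleting them, along with the part of the walk between them, contradicts minimality.
\end{proof}

Let $W_1$ be the set of vertices which are $\sim$-equivalent to a point of $X$. For $v\in W_1\setminus X$, let $e_v$ be the first edge of a shortest gray path from $v$ to $X$. For $v\in W\setminus W_1$, let $e_v$ be the first edge of a shortest path from $v$ to $W_1$. The map $v\mapsto e_v$ is injective, so by \eqref{eq:count} the edges not of the form $e_v$ have measure $\mu^1(\Psi)$.

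For $v\in W_1$, let $r(v)$ be the point of $X$ reached from $v$ by following the chosen edges, with $r(x)=x$ for $x\in X$. Let $\Psi'$ be the set of pairs $(r(s(e)),r(t(e)))$, where $e$ is a gray edge with endpoints in $W_1$ which is not of the form $e_v$. Then $\mu^1(\Psi')\leq\mu^1(\Psi)$, and $\Psi'\subseteq A$ by \eqref{eq:gray}. Applying $r$ to a walk without white edges shows that the restriction of $\sim$ to $X$ is contained in $H\vee\Psi'$. The claim now finishes the proof.
\end{proof}

\section{Cost of Locally Free Groups}

We first show that after a cheap set of edges is added to $R_J$, almost all of the generators of $R_J$ still belong to a forest which generates the enlarged relation.

\begin{prop}\label{prop:forest}
Let $(X,\mu)$ be a Bernoulli shift of $F$, let $J=\langle w,b\rangle$, and let $\Psi\subseteq R_F$ be a bounded set with $\mu^1(\Psi)\leq c_0$. Then $R_J\vee\Psi\neq R_F$. Moreover, there are Borel sets $X=U_0\supseteq U_1\supseteq\cdots$ with $\mu(U_n)\to0$, and forests $T_n$ over $X$ whose vertex sets contain $X$, such that for each $n$
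\begin{enumerate}
\item $T_n$ has an edge from $x$ to $xb$ for every $x\in X$, and an edge from $x$ to $xw$ for every $x\notin U_n$, and
\item the pairs in any bounded subset of $R_J\cup\Psi$ are joined in $T_n$ by paths of uniformly bounded length.
\end{enumerate}
\end{prop}

\begin{proof}
Write $c=\mu^1(\Psi)$. We build a graph $G_0$ over $X$ with labels in $\{a,b\}$. Start with the points of $X$, which we call \textbf{base vertices}. For each $x\in X$, add a \textbf{base edge} from $x$ to $xb$ with label $b$, and a directed path $\gamma_x$ from $x$ to $xw$ which reads $w$. For each $(x,xg)\in\Psi$, add a path from $x$ to $xg$ which reads the reduced word $g$. All of these paths have new interior vertices. Then $\nu(E_0)-\nu(V_0)=1+c$.

Let $G_n$, for $n\leq\infty$, be the graphs given by Proposition \ref{prop:fold} with $\eta=\delta/2$. Identifications only occur within fibers, so the base vertices remain distinct. We keep the names of the base vertices, the base edges and the paths $\gamma_x$ in every $G_n$.

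Fix $n\leq\infty$, and let $K\subseteq G_n$ be the subgraph formed by the base vertices, the base edges, and the paths $\gamma_x$. A base vertex $x$ is the source of at least two edges of $K$, namely its base edge and the first edge of $\gamma_x$. Any other vertex of $K$ is the source of at least one. Call a vertex of $K$ \textbf{exceptional} if it is the source of more edges of $K$ than this minimum. Define
\begin{align*}
D_n&=\{x\in X\mid\gamma_x\text{ passes through an exceptional vertex}\},\\
B_n&=\{x\in X\mid\text{the first edge of $\gamma_x$ ends at a base vertex}\},
\end{align*}
where the endpoints of $\gamma_x$ count as vertices it passes through.

\begin{claim}\label{cl:D}
$\mu(D_n)\leq29c$.
\end{claim}

\begin{proof}[Proof of Claim]
Every vertex outside $K$ is connected to $K$. Sending it to the first edge of a shortest path to $K$ defines an injection into the edges outside $K$. Hence
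\[
\nu(E(K))-\nu(V(K))\leq\nu(E_n)-\nu(V_n)\leq1+c.
\]
Counting the edges of $K$ by their sources, we see that the exceptional vertices have measure at most $c$. For each $0\leq j\leq28$, the map which sends $x$ to the $j$-th vertex of $\gamma_x$ is injective, and the claim follows.
\end{proof}

Below, we number the $a$-edges of $\gamma_x$ from $0$ to $6$, so that edge $i$ lies over $xp_i$. Edge $0$ is followed in $\gamma_x$ by an $a$-edge, and each of the others is followed by a $b$-edge. This has the following consequence.
\begin{itemize}
\item[($*$)] If the first edge of $\gamma_y$ is also $a$-edge number $i\geq1$ of $\gamma_x$, then its target is the source of two edges of $K$. So the target is either exceptional or a base vertex.
\end{itemize}

\begin{claim}\label{cl:B}
$(B_n\setminus D_n)P\subseteq B_n$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $x\in B_n\setminus D_n$, and let $e_0,\dots,e_6$ be the $a$-edges of $\gamma_x$. We show by induction that $e_i$ is the first edge of $\gamma_{xp_i}$ and ends at a base vertex. This holds for $i=0$. Suppose it holds for $i-1$. No vertex of $\gamma_x$ is exceptional, so the $b$-edges which follow $e_{i-1}$ are base edges. Thus $e_i$ starts at the base vertex $xp_i$. This vertex is not exceptional, so $e_i$ is the first edge of $\gamma_{xp_i}$. By ($*$), $e_i$ ends at a base vertex.
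\end{proof}

\begin{claim}\label{cl:small}
$\mu(B_n)\leq39c$ for all $n\leq\infty$.
\end{claim}

\begin{proof}[Proof of Claim]
Suppose $\mu(B_n)\leq\delta$. By Lemma \ref{lem:expand} and the previous two claims,
\[
4\big(\mu(B_n)-29c\big)\leq\mu\big((B_n\setminus D_n)P\big)\leq\mu(B_n),
\]
and so in fact $\mu(B_n)\leq39c<\delta/2$. Now $B_0=\varnothing$. Also, a point $x$ can lie in $B_{n+1}\setminus B_n$ only if two vertices over $xa$ are identified at this step, so $\mu(B_{n+1})\leq\mu(B_n)+\delta/2$. The claim follows by induction for finite $n$, and then for $B_\infty=\bigcup_nB_n$.
\end{proof}

We work in the folded graph $G_\infty$ from now on. If $(x,xa)\in R_J\vee\Psi$, then the base vertices $x$ and $xa$ are joined by a path without backtracking. This path reads the reduced word $a$, so it is the first edge of $\gamma_x$, and $x\in B_\infty$. Since $\mu(B_\infty)<1$, we conclude that $R_J\vee\Psi\neq R_F$.

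Let $U_0=X$. Given $U_n$ and $x\in U_n$, call an $a$-edge of $\gamma_x$ \textbf{private at stage $n$} if it lies on no $\gamma_y$ with $y\in U_n\setminus\{x\}$. Let $U_{n+1}$ be the set of $x\in U_n$ for which $\gamma_x$ has no such edge.

By ($*$), the first edge of $\gamma_x$ is private at stage $0$ whenever $x\notin B_\infty\cup D_\infty$. Therefore $\mu(U_1)\leq68c\leq\delta$. For $n\geq1$, Lemma \ref{lem:expand} then gives $\mu(U_nP)\geq4\mu(U_n)$. The points of $X$ which can be written in exactly one way as $xp_i$, with $x\in U_n$, form a set of measure at least
\[
2\mu(U_nP)-7\mu(U_n)\geq\mu(U_n).
\]
For such a point $xp_i$, the $a$-edge number $i$ of $\gamma_x$ is private at stage $n$. Each $x$ accounts for at most seven of these points, so $\mu(U_{n+1})\leq\frac67\mu(U_n)$. Thus $\mu(U_n)\to0$.

Finally, let $T_0=G_\infty$. For each $x\in U_n\setminus U_{n+1}$ choose an $a$-edge $e_x$ of $\gamma_x$ which is private at stage $n$. Obtain $T_{n+1}$ from $T_n$ by deleting these edges $e_x$ and adding, for each such $x$, an edge from $x$ to $xw$ with label $w$. By privacy, $T_n$ contains $\gamma_x$ for every $x\in U_n$. Also by privacy, the endpoints of $e_x$ are joined in $T_{n+1}$ by the new edge together with the rest of $\gamma_x$, a path of length $28$. This gives (1) and (2).

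It remains to see that $T_{n+1}$ is a forest if $T_n$ is. A cycle in $T_{n+1}$ must use a new edge, say the one from $x$ to $xw$. Replace each new edge in the cycle by the corresponding path $\gamma_y$. We get a closed path in the forest $T_n$ which crosses $e_x$ exactly once, and this is impossible.
\end{proof}

We can now prove the structural result.

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Part (1) follows from Propositions \ref{prop:bounded} and \ref{prop:forest}.

In part (2) the inequality $\geq$ is clear. For the other inequality, let $\Psi\subseteq R_F$ be a bounded set with $\mu^1(\Psi)<c_0$ and $R_{\Lambda'}\subseteq R_\Lambda\vee\Psi$. By Proposition \ref{prop:bounded}, it suffices to show that $C_{R_J}(R_{\Lambda'}\,|\,R_\Lambda)\leq\mu^1(\Psi)$.

Take $U_n$ and $T_n$ from Proposition \ref{prop:forest}. Let $T_n'\subseteq T_n$ consist of the edges listed in item (1) of that proposition, and let $A_n$ be the equivalence relation they generate on $X$. Since $\mu(U_n)\to0$, the relations $A_n$ increase to $R_J$.

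Choose finite generating sets $\Sigma\subseteq\Sigma'$ of $\Lambda$ and $\Lambda'$, and define
\[
\Theta_n=\{(x,xs)\mid x\in X,\ s\in\Sigma'\}\setminus A_n .
\]
This is a bounded subset of $R_J$, and $\mu^1(\Theta_n)\to0$. Let $H_n$ be generated by those pairs $(x,xs)$ with $s\in\Sigma$ which lie in $A_n$. Then $H_n\leq A_n\cap R_\Lambda$ and $R_\Lambda\subseteq H_n\vee\Theta_n$, so that
\[
R_{\Lambda'}\subseteq H_n\vee(\Psi\cup\Theta_n).
\]
Apply Lemma \ref{lem:grushko} to $T_n'\subseteq T_n$, the relation $H_n$, and the set $\Psi\cup\Theta_n$. We obtain $\Psi_n'\subseteq A_n\subseteq R_J$ with
\[
\mu^1(\Psi_n')\leq\mu^1(\Psi)+\mu^1(\Theta_n)\quad\text{and}\quad R_{\Lambda'}\cap A_n\subseteq R_\Lambda\vee\Psi_n'.
\]
Every pair $(x,xs)$ with $s\in\Sigma'$ lies in $A_n$ or in $\Theta_n$, so $R_{\Lambda'}\subseteq R_\Lambda\vee(\Psi_n'\cup\Theta_n)$. Hence
\[
C_{R_J}(R_{\Lambda'}\,|\,R_\Lambda)\leq\mu^1(\Psi)+2\mu^1(\Theta_n),
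\]
and we let $n\to\infty$.
\end{proof}

Next we rule out intermediate costs. We write $\U(\Delta)$ for the algebra of operators affiliated with the group von Neumann algebra of $\Delta$, and $I_\Delta$ for the augmentation ideal of $\Q[\Delta]$. If $L$ is a free group, then the division closure $\D(L)$ of $\Q[L]$ in $\U(L)$ is a division ring by Linnell's theorem \cite{Li93}. We use the following result of Jaikin-Zapirain \cite[Corollary 1.2]{JZ}. Let $H$ be a finitely generated subgroup of a free group $L$, and suppose that $\rk H\leq\rk H'$ for every finitely generated $H'$ with $H\leq H'\leq L$. Then the natural map
\begin{equation}\label{eq:indep}
\D(L)\otimes_{\Q[H]}I_H\to\D(L)\otimes_{\Q[L]}I_L
\end{equation}
is injective.

\begin{proof}[Proof of Theorem \ref{thm:locfree}]
Write $\Delta$ as an increasing union of nontrivial finitely generated subgroups $\Delta_n$, each having the least rank among the finitely generated subgroups of $\Delta$ which contain it. To do so, enumerate $\Delta$, and let $\Delta_{n+1}$ have least rank among the finitely generated subgroups containing $\Delta_n$ and the next element. The ranks are nondecreasing. Let $r\leq\infty$ be their limit.

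The map \eqref{eq:indep} is injective for $H=\Delta_n$ and $L=\Delta_{n+1}$. It stays injective after extending scalars from the division ring $\D(\Delta_{n+1})$ to $\U(\Delta)$. Since $H_1(\Delta_n;\U(\Delta))$ is the kernel of the map $\U(\Delta)\otimes_{\Q[\Delta_n]}I_{\Delta_n}\to\U(\Delta)$, the maps
\[
H_1(\Delta_n;\U(\Delta))\to H_1(\Delta_{n+1};\U(\Delta))
\]
are injective. Thus $H_1(\Delta;\U(\Delta))$ is an increasing union of modules of dimension $\beta_1^{(2)}(\Delta_n)=\rk\Delta_n-1$. Dimension is continuous along increasing unions \cite[Chapter 8]{Lu02}, and so
\begin{equation}\label{eq:betti}
\beta_1^{(2)}(\Delta)=r-1.
\end{equation}
Every free action of $\Delta$ has cost at least $r$ by \eqref{eq:gab}. If its cost is finite, then it is at most $\liminf_n\rk\Delta_n=r$ by Proposition \ref{prop:union}.
\end{proof}

Now we prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
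The elements $w$ and $b$ of $F$ do not commute, so they freely generate $J$. Hence the endomorphism $a\mapsto w$, $b\mapsto b$ of $F$ is injective, and $\Gamma$ is the increasing union of the free groups $F_n=\langle a_n,b\rangle$. For $n\geq1$, the pair $F_{n-1}\leq F_n$ is isomorphic to the pair $J\leq F$. Given an action of $\Gamma$, we write $R=R_\Gamma$ and $R_n=R_{F_n}$.

\medskip
\emph{Every free action has cost $2$ or $\infty$.} Each $F_n$ is nonabelian of rank two, so it lies in no subgroup of smaller rank. Thus $\beta_1^{(2)}(\Gamma)=1$ by \eqref{eq:betti}, and Theorem \ref{thm:locfree} applies.

\medskip
\emph{The Bernoulli shift has infinite cost.} The restriction of the Bernoulli shift $\Omega^\Gamma$ to $F_m$ is a Bernoulli shift of $F_m$, with base $\Omega^{F_m\backslash\Gamma}$. So Theorem \ref{thm:structure} applies to every pair $F_{m-1}\leq F_m$, with the same constant $c_0$. Fix $k$. We claim that
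\[
C_{R_m}(R_{k+1}\,|\,R_k)\geq c_0\quad\text{for all }m\geq k+1.
\]
For $m=k+1$ this is part (1) of Theorem \ref{thm:structure}. If the inequality failed for some $m\geq k+2$, then part (2), applied to $F_k\leq F_{k+1}\leq F_{m-1}$, would show that it fails for $m-1$. This proves the claim.

Every bounded subset of $R$ is contained in some $R_m$. By Proposition \ref{prop:bounded}, we conclude that
\[
C_R(R\,|\,R_k)\geq C_R(R_{k+1}\,|\,R_k)\geq c_0
\]
for every $k$. Proposition \ref{prop:union} now shows that $C(R)=\infty$.

\medskip
\emph{Some free mixing action has finite cost.} We propagate edges along a height function, as in \cite{OAI} and \cite{PW}. Fix $n\geq1$, let $M=2^{n+3}$, and identify $F_n$ with $F$. Given an action of $F_n$ and a measurable map $h$ to $\Z/M\Z$, call a point $z$ \textbf{good} if
\[
h(zp_6^{-1}p_i)=h(z)-6+i\quad\text{for }0\leq i\leq5.
\]
Consider the nonfree action on $\Z/M\Z\times[0,1]$ in which $a_n$ adds $1$ to the first coordinate and $b$ acts trivially. If $h$ is the first coordinate, then every point is good. Free groups have the Haagerup property, so by a theorem of Hjorth \cite{Hj09} their mixing actions are weakly dense in the space of all p.m.p.\ actions. Hence there is a mixing action of $F_n$ on a space $Z_n$, with a uniformly distributed map $h:Z_n\to\Z/M\Z$, such that the good points have measure greater than $1-1/M$.

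Let $X$ be the product of the Bernoulli shift of $\Gamma$ and the actions of $\Gamma$ coinduced from the $Z_n$, for $n\geq1$. Coinduction and countable products preserve mixing \cite{Kec10}, so the action on $X$ is free and mixing. Its restriction to $F_n$ factors onto $Z_n$, and we pull $h$ back to $X$. Define
\[
\Psi_n=\{(y,ya_n)\mid h(y)\in\{0,\dots,5\}\text{ or $y$ is not good}\},
\]
so that $\mu^1(\Psi_n)\leq7/2^{n+3}$.

We show that $(y,ya_n)\in R_{n-1}\vee\Psi_n$ for all $y$, by induction on $h(y)\in\{0,\dots,M-1\}$. We may assume that $y$ is good and $h(y)\geq6$. Put $x=yp_6^{-1}$, and consider the path which reads $w(a_n,b)$ from $x$ to $xa_{n-1}$. Its two ends are $R_{n-1}$-equivalent and its $b$-edges lie in $R_{n-1}$. Its first six $a_n$-edges start at points of smaller height than $y$, so they lie in $R_{n-1}\vee\Psi_n$. Hence so does the one remaining edge, which is $(y,ya_n)$.

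Thus $R_n=R_{n-1}\vee\Psi_n$ for every $n\geq1$, and
\[
C(R)\leq2+\sum_{n\geq1}\frac{7}{2^{n+3}}<\infty.
\]
By the first part of the proof, $C(R)=2$.
\end{proof}

\begin{rem}
Theorem \ref{thm:main} does not depend on \cite{JZ}. For the pair $J\leq F$, the map \eqref{eq:indep} is given by a triangular $2\times2$ matrix with diagonal entries $1$ and $\partial w/\partial a=p_0+\dots+p_6$. Both are nonzero, so injectivity follows from Linnell's theorem alone.
\end{rem}

\begin{cor}\label{cor:k}
For every $k\geq1$, the set of costs of the free p.m.p.\ actions of $\Gamma\times\Z/k\Z$ is $\{1+1/k,\ \infty\}$, and both values are attained by ergodic actions.
\end{cor}

\begin{proof}
Let $R$ be the orbit relation of a free action on $X$. The restriction of $R$ to a transversal for $\Z/k\Z$ is isomorphic, after normalizing the measure, to the orbit relation $S$ of the free action of $\Gamma$ on $X/(\Z/k\Z)$. Gaboriau's induction formula \cite[Proposition II.6]{Ga00} gives $C(R)-1=(C(S)-1)/k$. Every free ergodic action of $\Gamma$ on a space $Y$ arises in this way from the ergodic product action on $Y\times\Z/k\Z$. The corollary therefore follows from Theorem \ref{thm:main}.
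\end{proof}

\end{document}
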